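\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bL}{\mathbb L}
\newcommand{\bT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfd}{\mathsf d}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
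\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Unitary shtukas in analytic rank one]{The Beilinson-Bloch conjecture in analytic rank one for unitary shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the rank part of the Beilinson-Bloch conjecture, in analytic rank one, for stable cuspidal constituents of the moduli spaces of unramified unitary shtukas of any odd rank attached to a constant quadratic extension. When the twisted base-change $L$-function has a simple central zero, we determine the whole of the corresponding part of the Chow group, modulo rational equivalence. The cycles come from a motivic form of the Godement-Jacquet functional equation, and satisfy a Gross-Zagier style formula.
\end{abstract}

\maketitle

\section{Introduction}

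A main purpose of Gross-Zagier style formulas is to prove cases of the Beilinson-Bloch conjecture, which equates the dimension of a Chow group with the order of vanishing of an $L$-function. Chen-Howard \cite{CH} proved such a formula for $\mathrm U(2)$-shtukas, assuming the modularity conjecture of Feng-Yun-Zhang \cite{FYZ2}, and conjectured one in higher rank.

An intersection formula shows that there are enough cycles. One would also like to know that there are no others. In codimension greater than one this is a serious problem, as the Chow group is not known in general to be finite dimensional.

We prove both statements, in analytic rank one and in arbitrarily large codimension, for unitary shtukas attached to the constant quadratic extension of a function field. The results are unconditional.

\subsection{The moduli spaces}

Let $X$ be a smooth, projective, geometrically connected curve over $k=\mathbb F_q$, with $q$ odd. Put $k'=\mathbb F_{q^2}$ and $X'=X_{k'}$. Let $F'/F$ be the extension of function fields, and $\eta$ its quadratic character.

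Fix $n\ge1$ and a \emph{ramified} Hecke character $\chi$ of $F'$ with $\chi|_{\A_F^\times}=\eta^n$. It has finite order, and cuts out a cyclic cover $C\to X'$ with group $G$ and function field $F_\chi$. Its conductor comes from a divisor $\ff>0$ on $X$. Set
\[
\fL=\omega_X(\ff),\qquad N=n\deg(\fL).
\]

Let $\Sht^r$ be the $k'$-stack whose $S$-points are legs $y_1,\dots,y_r\in C(S)$ together with a chain
\[
E_0\subset E_1\subset\dots\subset E_r\cong{}^\tau E_0^*\otimes\fL
\]
of rank $n$ vector bundles on $X\times_kS$, in which $E_i/E_{i-1}$ is a line bundle on the graph of the image of $y_i$. Here $\tau$ is pullback by the $q$-Frobenius of $S$. Over $k'$ a hermitian bundle for $X'/X$ amounts to a vector bundle on $X$. Thus $\Sht^r$ is an open and closed part of the stack of $\fL$-twisted $\mathrm U(n)$-shtukas of \cite{FYZ1,FYZ2}, pulled back to $C^r$. It is a Deligne-Mumford stack, smooth over $C^r$ of relative dimension $r(n-1)$, and is empty unless $r\equiv N\pmod 2$.

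Chow groups have complex coefficients, and are defined as limits over open substacks of finite type. We also need half-integral codimensions. Following \cite{Ram}, fix an elliptic curve $A/k'$ with Frobenius endomorphism $q$, and a rank one idempotent $e\in\mathrm{End}(A)_\C\cong M_2(\C)$. For $i\in\frac12+\mathbb Z$, let
\[
\Ch^i(Z)\subset\Ch^{i+1/2}(Z\times A)
\]
be the summand cut out by $e\,h^1(A)$.

Let $\cA$ be the space of everywhere unramified functions on $\mathrm U_n(F)\backslash\mathrm U_n(\A_F)$. Fix an everywhere unramified cuspidal representation $\pi$ whose base change $\BC(\pi)$ is cuspidal. Equivalently \cite{LafL,LafV}, its Galois parameter is irreducible over $F'$. Let $\cA_\pi\subset\cA$ be the space of cusp forms with the same Hecke eigenvalues as $\pi$ away from $\ff$. It is nonzero and finite dimensional. A subscript $\pi$ on a Chow group means the $\chi$-isotypic part, localized at the maximal ideal $\fm$ defined by these eigenvalues.

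\subsection{Analytic rank one}

The generic fiber $M=\Sht^1_{F_\chi}$ is smooth of dimension $n-1$ over the global field $F_\chi$. It is an analogue of a unitary Shimura variety of signature $(n-1,1)$. The parameter of $\pi$ is expected to occur in its cohomology with multiplicity $\dim\cA_\pi$; see \cite{LZ}. The Beilinson-Bloch conjecture therefore takes the form
\[
\dim\Ch^{n/2}(M)_\pi\stackrel{?}{=}\dim\cA_\pi\cdot\mathrm{ord}_{s=1/2}L(s,\BC(\pi)\otimes\chi)
\]
when $N$ is odd. The sign of the functional equation is $(-1)^N$, so the central value then vanishes.

\begin{theorem}\label{thm:main}
Suppose that $n$ and $\deg(\ff)$ are odd, and that
\[
L'(1/2,\BC(\pi)\otimes\chi)\neq0.
\]
\begin{enumerate}
\item There is an isomorphism $\vartheta^1\colon\cA_\pi\cong\Ch^{n/2}(M)_\pi$.
\item The classes $\vartheta^1(f)$ are homologically trivial, and the $\ell$-adic Abel-Jacobi map is injective on them.
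\item $\Ch^i(M)_\pi=0$ for every $i\ne n/2$.
\end{enumerate}
\end{theorem}

This is proved in \S\ref{ss:final}. Already for $n=3$ it concerns codimension two cycles on the threefold $M\times A$.

For elliptic curves over $\mathbb Q$ the corresponding statement is the theorem of Gross-Zagier and Kolyvagin; see \cite{YZ} for the Gross-Zagier formula over function fields. On higher dimensional unitary Shimura varieties, Li-Liu \cite{LL} deduce the nonvanishing of a Chow group from a simple zero, and \cite{LTXZZ} bounds Selmer groups. Neither result bounds a Chow group from above. Over function fields, upper bounds are known for certain motives of abelian type \cite{Kah,Bro}, while the results on shtukas in \cite{CH,FYZ1,Wan} concern intersection numbers.

\begin{remark}
The proof uses that $F'/F$ is the constant extension and that there is no level structure. The covers in \cite{CH} are geometrically connected, and we do not prove the conjectures made there. Nor do we compare our classes with the special cycles of \cite{FYZ2}. As in those papers, the moduli spaces are not proper in general.
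\end{remark}

\subsection{More legs}

For $0\le r\le N$ with $r\equiv N\pmod2$ we construct classes $\vartheta^r(f)\in\Ch^{rn/2}(\Sht^r)$ for $f\in\cA$. For compactly supported $f'\in\cA$ we construct classes $\vartheta_c^r(f')$ in motivic cohomology with compact support. The two can be intersected. Write $\langle f,f'\rangle$ for the bilinear Petersson pairing.

\begin{theorem}\label{thm:GZ}
For any $n$, any $f\in\cA_\pi$, and any compactly supported $f'$,
\[
\sum_r\big(\vartheta^r(f)\cdot\vartheta^r_c(f')\big)\,(q^s-q^{-s})^r=\langle f,f'\rangle\,q^{Ns}L(s+1/2,\BC(\pi)\otimes\chi).
\]
\end{theorem}

The $L$-function here is a polynomial of degree $N$ in $q^{-2s}$. Its inverse roots are $\alpha_1^{\pm1},\dots,\alpha_{\lfloor N/2\rfloor}^{\pm1}$, together with $1$ if $N$ is odd. When they satisfy no further relation, we obtain the conjectures of Tate and Beilinson for any number of legs.

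\begin{theorem}\label{thm:legs}
Let $n$ be arbitrary, and suppose that the $\alpha_j$ are multiplicatively independent. For $r\equiv N\pmod2$, let $\nu_r$ be the number of $r$-tuples of inverse roots with product $1$. Then
\[
\dim\Ch^{rn/2}(\Sht^r)_\pi=\nu_r\dim\cA_\pi ,
\]
and the cycle class map identifies this group with the Frobenius invariants in $H^{rn}(\Sht^r_{\bar k},\bar{\mathbb Q}_\ell(rn/2))_\pi$. In all other codimensions $\Ch^i(\Sht^r)_\pi=0$.
\end{theorem}

The core of all three proofs is Theorem \ref{thm:FE}. It says that the $\chi$-twisted Hecke correspondence behaves, at the level of motives, like a vector space $V$ of dimension $N$ with trivial determinant. Because $F'/F$ is constant, partial Frobenius gives a bilinear form $b$ on $V$. When $N$ is odd, the Pfaffian minors of $b-b^t$ define a map $\det V\to V$. At a simple zero this map is an isomorphism onto the Frobenius-fixed summand of $V$, so it accounts for every cycle.

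The relation between cycles on shtukas and determinants of Selmer groups was proposed by Yun-Zhang. Related linear algebra for $\ell$-adic classes appears in the work of Liu-Wang \cite{LW}. Our use of covariants is modeled on the work of Xiao-Zhu \cite{XZ} on special fibers.

\subsection{Notation}

Fix $\C\cong\bar{\mathbb Q}_\ell$. Motives are \'etale motives with complex coefficients on algebraic stacks locally of finite type over $\bar k$; see \cite{CD} and \cite[Appendix A]{Kha}. We use the six operations, smooth descent, homotopy invariance, invariance under finite universal homeomorphisms, and the fact that a motive vanishing at all geometric points is zero. The symbol $\int_Z$ means $!$-pushforward from $Z$, and $M_c(Z)=\int_Z\one$.

Let $\bL=e\,h^1(A)[-1]\subset M_c(A)$. Then $\bL^2\cong\one(-1)[-2]$, and Frobenius acts on $\bL$ by $q$. For a smooth Deligne-Mumford stack $Z/\bar k$ of finite type,
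\[
\Ch^i(Z)=\Hom(M_c(Z),\bL^{2\dim Z-2i}),\qquad i\in\tfrac12\mathbb Z.
\]
If $Z$ is a countable union of finite type opens, one divides the right hand side by the maps that vanish on all compact objects. In either case morphisms of motives act on Chow groups.

We usually suppress the twists $(j)[2j]$. Our morphisms between motives of shtukas all preserve $i-\frac12\dim Z$. Hecke operators and $G$ act on Chow groups, and on $\cA$, by the transposes of their actions on $M_c$. We normalize class field theory so that $M_c(C_{\bar k})^\chi$ has $L$-function $L(s,\chi)$.

\section{Motives of Hecke correspondences}

This section takes place over $\bar k$, and shtukas play no part in it. We first show that Hecke correspondences obey the rules of tensor calculus in dimension $N$. We then prove Theorem \ref{thm:FE}, which computes their top exterior power.

\subsection{Hecke kernels}

Let $\Bun$ be the stack of rank $n$ vector bundles on $X$, and put $U=X\smallsetminus\ff$. A \emph{kernel} is a motive on $\Bun\times\Bun$. Kernels form a monoidal category under
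\[
KK'(E,E'')=\int_{E'}K(E,E')\otimes K'(E',E'').
\]

For $\mu\in\{\pm\}^r$, let $\Hk^\mu$ classify legs $y_i\in C$ and chains $E_0,\dots,E_r$, in which $E_i$ is an upper ($\mu_i=+$) or lower ($\mu_i=-$) modification of $E_{i-1}$ of length one at the image of $y_i$. It is smooth and proper over $\Bun$ of relative dimension $rn$. Push $\one$ forward along $(E_0,E_r)$, and let $H^\mu$ be the summand on which the $i^{\rm th}$ copy of $G$ acts by $\chi^{\mu_i}$. Then $H^\mu=H^{\mu_1}\cdots H^{\mu_r}$.

Let $Z(\mu,\nu)\subset\Hk^\mu\times_{\Bun}\Hk^\nu$ be the closed substack of pairs of chains that start at the same bundle and end at the same modification of it. It is proper over each factor. A cycle on it therefore defines a morphism $H^\mu\to H^\nu$, and composition is convolution of cycles. Every cycle we use has relative dimension $n(|\mu|+|\nu|)/2$ over $\Bun$.

\begin{lemma}\label{lem:small}
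The fibers of $Z(\mu,\nu)\to\Bun$ have dimension at most $n(|\mu|+|\nu|)/2$. At the generic point of a component of this dimension, the images of the legs in $X$ coincide exactly in disjoint pairs.
\end{lemma}

\begin{proof}
Group the legs by their image in $X$. The $t$ modifications in one group form a closed loop, so $t\ge2$. By semismallness of convolution \cite[Lemma 4.4]{MV}, such loops at a fixed point have dimension at most $t(n-1)/2$. Moving the point adds one dimension. Finally $1+t(n-1)/2\le tn/2$, with equality only for $t=2$.
\end{proof}

Modifications at distinct points commute, which gives a birational map $\Hk^{\mu_1\mu_2}\dashrightarrow\Hk^{\mu_2\mu_1}$. The closure of its graph defines the \emph{crossing} $\sfs$. The loci $\{y_1=y_2,\ E_0=E_2\}$, of codimension $n$, define
\[
\sfc\colon\one\to H^+H^-,\qquad\sfc'\colon\one\to H^-H^+,\qquad\sfd\colon H^-H^+\to\one .
\]

Recall the oriented Brauer category $\mathcal{OB}(N)$, the free rigid symmetric monoidal $\C$-linear category on one object of dimension $N$. By \cite[Theorem 1.1]{BCNR}, it is generated as a monoidal category by a coevaluation, an evaluation, and the crossing of two positive strands. The relations are the two zigzag identities, the Coxeter relations, the invertibility of the mate of the crossing, and the value $N$ for a closed loop.

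\begin{proposition}\label{prop:brauer}
The morphisms $\sfc$, $\sfd$, and $-\sfs$ define a monoidal functor from $\mathcal{OB}(N)$ to kernels, and every crossing is sent to $-\sfs$. Moreover
\begin{equation}\label{flop}
\sfs\circ\sfc=(-1)^{n-1}\sfc'.
\end{equation}
\end{proposition}

\begin{proof}
In $\Hk^{+-+}$ the loci $\{y_1=y_2,E_0=E_2\}$ and $\{y_2=y_3,E_1=E_3\}$ meet transversally in $\Hk^+$. This gives one zigzag identity, and the other is the same.

Next consider the Coxeter relations, the relation $\sfs^2=1$ for mixed signs, and the assertion that a mate of $\sfs$ is again $\sfs$. Each compares two cycles supported where the legs of source and target are matched by one given permutation. By Lemma \ref{lem:small} it may be checked where the legs of the source have distinct images in $X$. There the modifications are independent, and the identity is either obvious or a zigzag identity.

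Over $U$, the birational map $\Hk^{+-}\dashrightarrow\Hk^{-+}$ is a standard flop along a family of $\mathbb P^{n-1}$'s with normal bundle $\mathcal O(-1)^n$. By the excess intersection formula on the common blow-up, the multiplicity in \eqref{flop} is the coefficient of $h^{n-1}$ in $(1-h)^{n-1}$.

Lastly, $\sfd\circ\sfc'$ is the product of two numbers. One is the self-intersection $(-1)^{n-1}n$ of $\mathbb P^{n-1}$ in its cotangent bundle. The other is the $\chi$-part of the self-intersection of the diagonal of $C$. That is the Euler characteristic of $H^*(C)^\chi$, which is $-\deg\fL$ by the conductor formula. Hence $\sfd\circ(-\sfs)\circ\sfc=N$.
\end{proof}

\begin{remark}\label{rem:frozen}
A crossing is defined before its legs are integrated out, so a leg may be frozen at a point of $U$. For frozen legs we use the fiberwise versions of $\sfc$ and $\sfd$. The dimension count of Lemma \ref{lem:small}, with two legs tied together, shows that these also pass through crossings.
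\end{remark}

Geometric class field theory gives a multiplicative local system $\mathcal L_\chi$ on the generalized Picard scheme $\mathrm{Pic}_\ff$, whose pullback to $U^d$ is $\chi^{\boxtimes d}$. Let $\Hk_d^\circ$ classify maps $E\to E'$ of colength $d$ that are invertible along $\ff$. The determinant maps it to $\mathrm{Pic}_\ff$, and we define a kernel
\[
K_d=\int_{\Hk_d^\circ}{\det}^*\mathcal L_\chi.
\]

\begin{lemma}\label{lem:sym}
$K_d$ is the summand of $(H^+)^d$ fixed by the crossings $\sfs$.
\end{lemma}

\begin{proof}
The locus where a leg lies over $\ff$ contributes nothing to $(H^+)^d$, because inertia acts trivially on it while $\chi$ is ramified. Thus $(H^+)^d=\int_{\Hk_d^\circ}\det^*\mathcal L_\chi\otimes p_*\one$, where $p$ is the stack of complete flags between $E$ and $E'$. The map $p$ is a proper small map of smooth stacks, generically Galois with group $S_d$. Pullback and Gysin pushforward along $p$ compose to $d!$ in one order. In the other order they compose to $\sum_{w\in S_d}w$, since by smallness this can be checked generically.
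\end{proof}

\subsection{Poisson summation}

Let $\mathcal L_\psi$ be a nontrivial Artin-Schreier motive on $\mathbb A^1$. Its integral is zero, so Fourier inversion holds for motives on vector bundles. We need the following special case of derived Fourier analysis \cite{FK,Zho}, together with a uniqueness statement.

Let $\cV\to B$ be a vector bundle stack, locally of the form $[P_1/P_0]$ for a map of vector bundles $P_0\to P_1$. Its dual $\cV^\vee$ is locally $\ker(P_1^*\to P_0^*)$. Define motives on $\cV$ by
\[
\delta=0_!\one,\qquad\delta'(v)=\int_{g\in\cV^\vee}\mathcal L_\psi(\langle v,g\rangle).
\]

\begin{lemma}\label{lem:poisson}
There is an isomorphism $\delta\cong\delta'$, with a twist depending only on the rank of $\cV$. It is unique up to a locally constant scalar on $B$.
\end{lemma}

\begin{proof}
Let $\mathrm{FT}$ be the Fourier transform from $\cV$ to $\cV^\vee$. Locally on $B$, let $u\colon P_1\to\cV$ be the quotient map and $i\colon\cV^\vee\to P_1^*$ the inclusion. Integration over $P_0$ gives $\mathrm{FT}_{P_1}\circ u^*\cong i_*\circ\mathrm{FT}$. The functors $\mathrm{FT}_{P_1}$, $u^*$, and $i_*$ are fully faithful. Hence $\mathrm{FT}$ is fully faithful locally, and so globally by descent.

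Clearly $\mathrm{FT}(\delta)=\one$. The integral over $v\in\cV$ of $\mathcal L_\psi(\langle v,g+g'\rangle)$ is a Tate motive on the closed locus $g+g'=0$, and is zero elsewhere. Thus $\mathrm{FT}(\delta')$ is a twist of $\one$. This gives the isomorphism. It also shows that $\mathrm{End}(\delta)=\mathrm{End}(\one_{\cV^\vee})$, which consists of the locally constant functions on $B$.
\end{proof}

Take $B=\Bun\times\Bun$, and let $D$ be an effective divisor, possibly varying in a family. Let $\cV$ be the stack of extensions of $E$ by $E'(-D)$. By Serre duality $\cV^\vee=\Hom(E',E\otimes\omega_X(D))$. Put $Q_D=\Hom(E|_D,E'|_D)$. The fiber of the connecting map $\partial\colon Q_D\to\cV$ over the zero section is $\Hom(E,E')$. For any motive $\cS$ on $Q_D$, integrating $\cS\otimes\partial^*\delta\cong\cS\otimes\partial^*\delta'$ gives
\begin{equation}\label{poisson}
\int_{f\in\Hom(E,E')}\cS(f|_D)\ \cong\int_{g\in\Hom(E',E\otimes\omega_X(D))}\widehat\cS(g|_D),
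\end{equation}
functorially in $\cS$. The Fourier transform is taken for the pairing $\mathrm{Res}\,\mathrm{tr}(gf)$.

\subsection{The functional equation}

Let $J$ be the kernel given by the graph of $E\mapsto E\otimes\fL$. Let $\cH$ be the version of $H^+$ in which the leg $x\in U$ is kept as a parameter.

\begin{theorem}\label{thm:FE}
\mbox{}
\begin{enumerate}
\item $K_d=0$ for $d>N$.
\item There is an isomorphism $\theta\colon K_N\cong J\otimes\bL^{nN}$, with no twist suppressed.
\item One can choose $\theta$ so that it carries the crossing $K_N\cH\cong\cH K_N$ to the obvious isomorphism $J\cH\cong\cH J$.
\end{enumerate}
\end{theorem}

The $K_d$ are motivic versions of the averaging functors of \cite{FGV}. For $n=1$ the theorem goes back to Deligne's computation of $\epsilon$-factors by symmetric powers. The proof follows Godement-Jacquet \cite{GJ}.

\begin{proof}[Proof of (1) and (2)]
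Let $\cS$ be the extension by zero of $\det^*\mathcal L_\chi$ from the invertible locus in $Q_\ff$. Where $\deg E'-\deg E=d$, the left hand side of \eqref{poisson} is $K_d$.

We claim that $\widehat\cS$ vanishes at every non-invertible $g$. Suppose $g$ is singular at a point $x$ of multiplicity $m$ in $\ff$. Choose a rank one idempotent $\varepsilon$ of $E'|_{mx}$ such that $g\varepsilon$ vanishes at $x$. Consider the automorphisms $h=1+(u-1)\varepsilon$, with $u$ a unit congruent to $1$ modulo $(m-1)x$. They form a group $\mathbb G_m$ or $\mathbb G_a$, and satisfy $gh=g$. Under $f\mapsto hf$ the motive $\cS$ transforms by a character local system on this group, which is nontrivial by the definition of the conductor. The integral of such a local system is zero, since an isogeny of $\mathbb G_m$ or $\mathbb G_a$ induces an isomorphism of motives. This proves the claim.

Thus only injective maps $g\colon E'\to E\otimes\fL$ contribute to \eqref{poisson}. They have colength $N-d$, which proves (1).

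For $d=N$ they are isomorphisms. Hence $K_N$ is the pushforward, along the graph defining $J$, of a motive $\mathcal G$ on $\Bun$. This motive depends only on $E|_\ff$, so it comes from the classifying stack of the connected group $\GL_n(\mathcal O_\ff)$.

To find its fiber, integrate $K_N(E,\mathcal O^n)$ over $E$. The result is the integral of $\det^*\mathcal L_\chi$, extended by zero, over the Quot scheme of length $N$ quotients of $\mathcal O^n$. The Bia\l ynicki-Birula strata of this scheme are affine bundles of rank $\sum(i-1)d_i$ over $\prod_{i=1}^n\mathrm{Sym}^{d_i}X$, where $\sum d_i=N$; see \cite{Bif}. The map to $\mathrm{Sym}^NX$ is torus invariant. So a stratum contributes
\[
\bL^{2\sum(i-1)d_i}\otimes\bigotimes_i\mathrm{Sym}^{d_i}\big(M_c(C)^\chi\big).
\]

Put $N_1=\deg\fL$. By Tate's isogeny theorem \cite{Tat}, $M_c(C)^\chi$ is a sum of $N_1$ odd invertible motives $M_\alpha$, each determined by its Frobenius eigenvalue $\alpha$. They satisfy $M_\alpha\otimes M_{q^2/\alpha}\cong\bL^2$, and $M_{\pm q}\cong\bL$ over $\bar k$. Both duality and the Galois conjugation of $F'/F$ exchange $\chi$ with $\chi^{-1}$, so the eigenvalues are stable under $\alpha\mapsto q^2/\alpha$. It follows that $\mathrm{Sym}^{d_i}$ is zero for $d_i>N_1$, and is $\bL^{N_1}$ for $d_i=N_1$.

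Only the stratum with all $d_i=N_1$ survives, and the fiber of $\mathcal G$ is $\bL^{nN}$. A descent datum on this invertible motive is a locally constant character of a connected group. Therefore $\mathcal G$ is constant.
\end{proof}

\begin{proof}[Proof of (3)]
Work over the stack of triples $(x,E,E')$ with $x\in U$ and $\deg E'-\deg E=N+1$. Let $\mathbb P_1$ classify modifications $E_1\subset E'$ of length one at $x$, and let $\mathbb P_2$ classify such modifications $E\subset E_2$. Let $W_i\subset Q_x\times\mathbb P_i$ be the subbundle of maps that land in the corresponding hyperplane of $E'_x$ (for $i=1$), or that kill the corresponding line in $E_x$ (for $i=2$). Let $\cS_i$ be the pushforward of $\one$ from $W_i$ to $Q_x$.

The kernels $K_N\cH$ and $\cH K_N$ are the left hand sides of \eqref{poisson} for $D=\ff+x$ and the motives $\cS\boxtimes\cS_1$ and $\cS\boxtimes\cS_2$. The $W_i$ are the two small resolutions of the determinant hypersurface. They pull back to small resolutions of the divisor $\{\det f(x)=0\}$ in $U\times\Hk^\circ_{N+1}$. The crossing is a morphism over this divisor, and is generically the identity. By smallness it is the pullback of the generically identical isomorphism $\cS_1\cong\cS_2$. On the right hand side of \eqref{poisson}, it is therefore induced by an isomorphism
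\begin{equation}\label{dualswap}
\widehat\cS\boxtimes\widehat\cS_1\cong\widehat\cS\boxtimes\widehat\cS_2
\end{equation}
of motives on the space of maps $g\colon E'\to E\otimes\fL(x)$.

Now $\widehat\cS_i$ is the pushforward of $\one$ from the annihilator $W_i^\perp$. The condition $g|_x\in W_i^\perp$ says that $g(E_1)\subset E\otimes\fL$, respectively that $g(E')\subset E_2\otimes\fL$. On the support of $\widehat\cS$ these inclusions are equalities, by degrees. So both sides of \eqref{dualswap} are invertible motives, extended by zero, on the locus $\Gamma$ where $g^{-1}\colon E\otimes\fL\to E'$ is a modification of length one at $x$.

We compare this with $\theta$. Over $\mathbb P_i$, the stack $\cV$ that defines $\theta$ for the pair $(E,E_1)$, respectively $(E_2,E')$, is the quotient by $W_i$ of the stack $\cV$ attached to $(E,E',\ff+x)$. Pushforward along this quotient takes $\delta$ to $\delta$. It takes $\delta'$ to $\delta'$, since integration over $W_i$ cuts out $W_i^\perp$. By the uniqueness in Lemma \ref{lem:poisson}, the two Poisson isomorphisms agree up to a locally constant scalar.

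It follows that the crossing, transported by $\theta$, differs from the obvious isomorphism by an automorphism of an invertible motive on $\Gamma$. The connected components of $\Gamma$ are indexed by $j=\deg E$, so this automorphism is a sequence of scalars $\kappa_j$. Rescaling $\theta$ by $t_j$ in degree $j$ multiplies $\kappa_j$ by $t_{j+1}/t_j$. We may thus arrange that all $\kappa_j=1$.
\end{proof}

Let $V$ be the standard representation of $\GL_N$. By the fundamental theorems of invariant theory, $\mathrm{Rep}(\GL_N)$ is the additive idempotent completion of the quotient of $\mathcal{OB}(N)$ by the antisymmetrizer on $N+1$ strands. Proposition \ref{prop:brauer}, Lemma \ref{lem:sym}, and Theorem \ref{thm:FE} now give the following.

\begin{corollary}\label{cor:rep}
Up to Tate twists, there is a monoidal functor from $\mathrm{Rep}(\GL_N)$ to kernels, with
\[
V\mapsto H^+,\qquad V^*\mapsto H^-,\qquad\det V\mapsto J\otimes\bL^{nN}.
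\]
\end{corollary}

\section{Chow groups of moduli spaces of shtukas}

We now bring in Frobenius. In \S\ref{ss:frob} it is turned into a bilinear form on $V$, and in \S\ref{ss:L} the associated characteristic polynomial is identified with the $L$-function. The theorems of the introduction are then deduced by linear algebra.

\subsection{Partial Frobenius as a bilinear form}\label{ss:frob}

Put $\varphi(E)={}^\tau E^*\otimes\fL$. Choose $\sigma\in\mathrm{Gal}(F_\chi/F)$ that is nontrivial on $F'$, and let $\varphi$ act on $C$ as the $k'$-morphism $\sigma^{-1}\circ\Frob_q$. It conjugates each element of $G$ to its inverse, and $\varphi^2=\sigma^{-2}\circ\Frob_{q^2}$. As $\sigma^2$ is the transfer of $\sigma$, our hypothesis on $\chi$ says that
\begin{equation}\label{sign}
\chi(\sigma^2)=(-1)^n.
\end{equation}

For a kernel $K$, set
\[
T(K)=\int_{E\in\Bun}K(E,\varphi E).
\]
Using Corollary \ref{cor:rep}, we also write $T(W)$ for $W\in\mathrm{Rep}(\GL_N)$. By base change, $T(V^{\otimes r})=M_c(\Sht^r_{\bar k})^\chi$.

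The substitution $(E_0,E_1)\mapsto(E_1,\varphi E_0)$ is the relative Frobenius of $\Hk^\pm$ over $\Bun$. It is a finite universal homeomorphism, so pullback along it is an isomorphism
\[
T(KH^\mp)\cong T(H^\pm K),
\]
natural in $K$. We call it \emph{rotation}. A crossing followed by a rotation gives isomorphisms
\[
\beta\colon T(V\otimes W)\to T(V^*\otimes W),\qquad\beta\colon T(V^*\otimes W)\to T(V\otimes W),
\]
natural in $W$. By \eqref{sign}, the usual partial $q^2$-Frobenius at a leg is $(-1)^n\beta^2$. We normalize it as $\Phi=(-q)^{-n}\beta^2$. The product of the $\Phi$'s at all legs is $q^{-rn}$ times the Frobenius of $\Sht^r$. Galois descent therefore gives
\begin{equation}\label{descent}
\Ch^i(\Sht^r)^\chi=\{z\in\Ch^i(\Sht^r_{\bar k})^\chi:\ z\circ\Phi^{\otimes r}=q^{rn-2i}z\}.
\end{equation}

Let $Y$ be the affine variety of isomorphisms $b\colon V\to V^*$. A \emph{covariant} $W\to W'$ is a $\GL_N$-equivariant morphism $Y\to\Hom(W,W')$.

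\begin{proposition}\label{prop:cov}
The functor $T$ extends to covariants, in such a way that $b$ acts as $\beta$ and
\[
\Phi=(b^t)^{-1}b.
\]
\end{proposition}

\begin{proof}
By naturality, applying $\beta$ at two adjacent legs is the same as moving the pair across the other legs and then rotating both. Rotation of a pair commutes with the crossing of that pair, because Frobenius commutes with correspondences of degree zero. Hence the operators $\beta$ at different legs commute. Frobenius pullback multiplies a cycle of codimension $n$ by $q^n$, and so
\begin{equation}\label{rotatecup}
(\beta\otimes\beta)\circ\sfc'=q^n\sfc.
\end{equation}

We now use a construction of Drinfeld, as in \cite{LZ}. Fix a test motive $M_0$. Since $\mathrm{Rep}(\GL_N)$ is semisimple, there is an algebraic representation $\mathcal M$, possibly of infinite dimension, such that
\[
\bigoplus_j\Hom(M_0,T(W)(j)[2j])=(W\otimes\mathcal M)^{\GL_N}
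\]
naturally in $W$. The natural isomorphism $\beta$ is then an equivariant isomorphism $V\otimes\mathcal M\to V^*\otimes\mathcal M$. This is an invertible matrix $b$ of endomorphisms of $\mathcal M$, and its entries commute by the first paragraph. Thus $\mathcal M$ is an equivariant $\mathcal O(Y)$-module, functorially in $M_0$. Yoneda's lemma gives the action of covariants.

Let $b'$ be the matrix of $\beta$ on $V^*$. By \eqref{flop}, $\sfc'$ is $(-1)^n$ times the coevaluation in $V^*\otimes V$. So \eqref{rotatecup} reads $b'b^t=(-q)^n$, and $\Phi=(-q)^{-n}b'b=(b^t)^{-1}b$.
\end{proof}

In particular $\Phi$ preserves the form $b$, and $\det\Phi=1$.

\subsection{Connection with the $L$-function}\label{ss:L}

Let $x\nmid\ff$ be a place of $F'$, of degree $\deg x$ over $k'$, and put $q_x=q^{2\deg x}$. Define an endomorphism $S_{x,m}$ of $T(W)$ as follows. Create two legs frozen at a point over $x$, apply the $q_x^m$-partial Frobenius to the positive one, and annihilate them by $\sfd\circ\sfs$. These are motivic versions of the excursion operators of V.~Lafforgue. By Remark \ref{rem:frozen} and the first paragraph of the last proof, they commute with each other and with all covariants. Let $\bT$ be the polynomial ring on the symbols $S_{x,m}$.

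We use two known facts about their $\ell$-adic realizations. Write $a_{x,1},\dots,a_{x,n}$ for the Satake parameters of the base change of a variable unramified representation.
\begin{itemize}
\item[(a)] Where the other legs avoid the place of $F$ below $x$, the cohomological correspondence $S_{x,m}$ is the spherical Hecke correspondence with Satake transform $q_x^{m(n-1)/2}\sum_ia_{x,i}^m$. This is the $S=T$ theorem. See \cite[Proposition 6.2 and its proof, \S12]{LafV} and \cite[Theorem 6.0.1]{XZ}.
\item[(b)] On the $\chi$-part of the compactly supported cohomology of the fiber of $\Sht^1$ at $x$, Frobenius is killed by the polynomial $\prod_i(t-\chi(x)q_x^{(n-1)/2}a_{x,i})$, whose coefficients lie in $\bT$. This is the Eichler-Shimura relation \cite[Proposition 7.1, \S12]{LafV}.
\end{itemize}

Fact (a) also holds for motives. Indeed, $S_{x,m}$ is given by a cycle of the same dimension as the stack of shtukas, supported on the stack of bounded isogenies at the place below $x$. That stack is finite \'etale over the stack of shtukas. The cycle is thus a combination of connected components, and is determined by its $\ell$-adic class.

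So $\bT$ acts on $\Ch^*(M)$ through the usual Hecke algebra away from $\ff$, and extends that action to $\Sht^r$. We regard $\fm$ as a maximal ideal of $\bT$.

\begin{proposition}\label{prop:det}
There is a $\bT$-equivariant isomorphism $T(\det V)\cong\cA_c\otimes\bL^{nN}$, where $\cA_c\subset\cA$ consists of the compactly supported functions. The Chow group of this motive is $\cA$, concentrated in middle codimension. Moreover $\cA_\fm=\cA_\pi$.
\end{proposition}

\begin{proof}
$T(J)$ is the motive of the stack $\{E\cong{}^\tau E^*\}$. This is the discrete groupoid of unimodular hermitian bundles on $X'$, whose set of isomorphism classes is the double quotient on which $\cA$ is defined. The isomorphism now comes from Theorem \ref{thm:FE}(2). By Theorem \ref{thm:FE}(3) it respects crossings with a frozen positive leg. Taking mates, it also respects those with a frozen negative leg. So it commutes with $S_{x,m}$, which acts on $T(J)$ as a Hecke operator by (a).

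The unramified cusp forms on proper Levi subgroups fall into finitely many families of unramified twists. The systems of eigenvalues induced from them form a closed subset of $\mathrm{Spec}\,\bT$. Their Galois parameters are reducible, so this subset does not contain $\fm$. Hence some $t\notin\fm$ kills the cuspidal components of all proper constant terms of all $f\in\cA$. By induction on the Levi subgroup, $tf$ is cuspidal. The cusp forms are a finite dimensional semisimple $\bT$-module, and the last claim follows.
\end{proof}

Put $P(u)=\det(1-u\Phi)\in\mathcal O(Y)^{\GL_N}[u]$.

\begin{proposition}\label{prop:L}
The coefficients of $P$ act on $T(W)$ by elements of $\bT$ that are independent of $W$. Modulo $\fm$,
\[
P(q^{-2s})=L(s+1/2,\BC(\pi)\otimes\chi).
\]
\end{proposition}

\begin{proof}
The invariant $\mathrm{tr}(\Phi^m)$ acts as $-\sfd\circ\sfs\circ(\Phi^m\otimes1)\circ\sfc$. Keep the two new legs as parameters in $C\times C$. Then $\sfc$ is fiberwise creation followed by the Gysin map of the diagonal. Likewise $\sfd$ is restriction to the diagonal, followed by fiberwise annihilation and integration over $C$. The map $\Phi^m\otimes1$ covers $\Frob_{q^2}^m\times1$.

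The graph of $\Frob_{q^2}^m$ meets the graph of each $\gamma\in G$ transversally. By base change for Gysin maps, the composite is a sum of fiberwise composites over the intersection points, weighted by the projector for $\chi$. Points over $\ff$ cancel, since $\chi$ is nontrivial on inertia. We obtain
\[
\mathrm{tr}(\Phi^m)=-q^{-mn}\sum_{\substack{x\nmid\ff,\ j\ge1\\ j\deg x=m}}\deg(x)\,\chi(x)^jS_{x,j}.
\]
Insert this in $\log P(u)=-\sum_m\mathrm{tr}(\Phi^m)u^m/m$ and use (a). The result is the Euler product of the $L$-function, whose factors at $\ff$ are $1$.
\end{proof}

By L.~Lafforgue \cite{LafL}, the $a_{x,i}$ attached to $\pi$ have absolute value one. By Deligne's purity theorem, so do the roots of $P$ modulo $\fm$.

\subsection{Pfaffian classes}

In a basis $e_i$ of $V$, define covariants
\[
a=\sum_{i,j}b_{ij}\,e_i^*\wedge e_j^*,\qquad a'=\sum_{i,j}(b^{-1})_{ji}\,e_i\wedge e_j.
\]
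For $r=N-2j\ge0$, let
\[
p_r\colon\det V\to\Lambda^rV,\qquad p'_r\colon\Lambda^rV\to\det V
\]
be contraction with $a^j/j!$ and multiplication by $(a')^j/j!$. Both commute with the action of $\Phi$, because $\Phi$ preserves $b$.

Regard $\Lambda^rV$ as a summand of $V^{\otimes r}$. By Proposition \ref{prop:det}, an element $f\in\cA$ is a morphism out of $T(\det V)$, and an element $f'\in\cA_c$ is a morphism into it. Define
\[
\vartheta^r(f)=f\circ p'_r,\qquad\vartheta_c^r(f')=p_r\circ f'.
\]
The first lies in $\Ch^{rn/2}(\Sht^r)$ by \eqref{descent}. The second lies in $\Hom(\bL^{rn},M_c(\Sht^r_{\bar k}))$. Their intersection number is their composite.

\begin{proof}[Proof of Theorem \ref{thm:GZ}]
By Proposition \ref{prop:L}, it suffices to prove the identity
\begin{equation}\label{pfaff}
\sum_rp'_rp_r\cdot(u^{-1/2}-u^{1/2})^r=u^{-N/2}P(u)
\end{equation}
of functions on $Y$. We may check it on the dense subset where $\Phi$ has distinct eigenvalues. There $b$ is an orthogonal sum of blocks $\left(\begin{smallmatrix}0&1\\ \alpha_i&0\end{smallmatrix}\right)$, together with a line if $N$ is odd. On the $i^{\rm th}$ block, $a$ and $a'$ have coefficients $1-\alpha_i$ and $1-\alpha_i^{-1}$. Hence $p'_rp_r$ is the $j^{\rm th}$ elementary symmetric function of the numbers $2-\alpha_i-\alpha_i^{-1}$. Now use
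\[
(u^{-1/2}-u^{1/2})^2+2-\alpha-\alpha^{-1}=u^{-1}(1-\alpha u)(1-\alpha^{-1}u).\qedhere
\]
\end{proof}

\subsection{Determination of the Chow groups}\label{ss:final}

Let $R\subset\mathcal O(Y)^{\GL_N}$ be the subalgebra generated by the coefficients of $P$. Let $\fp\subset R$ be the maximal ideal that kills $\cA_\pi$. Write $\Ch(W)_\fm$ for the localization of the total Chow group of $T(W)$.

By Proposition \ref{prop:L}, this is a contravariant functor from covariants to $R_\fp$-modules. Equivariant maps commute with flat base change in $R$. So for any flat $R_\fp$-algebra $R'$, the functor $\Ch(-)_\fm\otimes_{R_\fp}R'$ is defined on all equivariant direct summands of the bundles $W$ over $Y_{R'}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with the integral model. As $N$ is odd, $\det(b-b^t)=0$, and so $P(u)=(1-u)P_1(u)$. The hypothesis on the derivative says that $P_1(1)$ is a unit in $R_\fp$. By Cayley-Hamilton there is an equivariant decomposition
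\[
V=V_0\oplus V'
\]
over $Y_{R_\fp}$. Here $V_0$ is a line bundle on which $\Phi=1$, and $\Phi-1$ is invertible on $V'$.

The map $p_1$ lands in $V_0$, and $p'_1$ kills $V'$. By \eqref{pfaff}, $p'_1p_1=P_1(1)$ is a unit. Therefore $p_1$ and $p'_1$ are isomorphisms between the line bundles $\det V$ and $V_0$. By \eqref{descent} and Proposition \ref{prop:det},
\[
\vartheta^1\colon\cA_\pi=\Ch(\det V)_\fm\cong\Ch(V_0)_\fm=\Ch^{n/2}(\Sht^1)_\pi.
\]
For $i\ne n/2$, the covariant $\Phi-q^{n-2i}$ is invertible over $R_\fp$, since the roots of $P$ modulo $\fp$ have absolute value one. So $\Ch^i(\Sht^1)_\pi=0$.

Restriction from $\Sht^1$ to $M$ is $\bT$-linear, and is surjective because cycles have closures. This proves (3), and the surjectivity in (1). It remains to prove (2) in the following form, which also gives the injectivity in (1): for $0\ne f\in\cA_\pi$, the class $z=\vartheta^1(f)$ is homologically trivial on $M$ and has nonzero Abel-Jacobi image.

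Let $h\colon\Sht^1\to C$ be the leg map. By duality, $z$ gives a functional on the sheaf $R^{n-2}h_!\bar{\mathbb Q}_\ell$. This functional is killed by $\fm$. On its stalk at $x\nmid\ff$, Frobenius acts by $q_x^{(n-2)/2}$. The roots in (b) have absolute value $q_x^{(n-1)/2}$, so these stalks vanish. Hence $z$ is homologically trivial on the geometric generic fiber.

Next let $\xi\in H^n_c(\Sht^1_{\bar k})$ be the class of $\vartheta_c^1(\bar f)$. It is killed by $\fm$, and has Frobenius eigenvalue $q^n$. Its restriction to the fiber at $x\nmid\ff$ has eigenvalue $q_x^{n/2}$, and so vanishes by (b). Its restrictions over $\ff$ vanish because $\chi$ is ramified. Thus the section of $R^nh_!\bar{\mathbb Q}_\ell$ defined by $\xi$ is zero. This sheaf is a filtered colimit over finite type opens, and $C$ is quasi-compact. We can therefore represent $\xi$ in $H_c^n(\Omega_{\bar k})$, for a finite type open $\Omega\subset\Sht^1$, by a class that restricts to zero on every fiber of $\Omega\to C$. By Theorem \ref{thm:GZ},
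\[
z\cdot\xi=\frac{\langle f,\bar f\rangle}{2\log q}\,L'(1/2,\BC(\pi)\otimes\chi)\ne0.
\]

Suppose that the Abel-Jacobi image of $z$ on $\Omega_{F_\chi}$ were zero. By the Leray spectral sequence, the class of $z$ would vanish on the part of $\Omega_{\bar k}$ over a small dense affine open of $C_{\bar k}$. It would then be a sum of Gysin images of classes on closed fibers. These pair to zero with $\xi$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:legs}]
Let $R'$ be the completion of $R_\fp$. The roots of $P$ modulo $\fp$ are simple, so they lift to $R'$, and the lifts still occur in inverse pairs. Over $Y_{R'}$, the bundle $V$ is therefore a sum of eigenlines $V_{\pm j}$ of $\Phi$, together with $V_0$ if $N$ is odd. The form $b$ trivializes $V_j\otimes V_{-j}$. So $\det V$ is trivial if $N$ is even. If $N$ is odd, then $\det V\cong V_0$ and $b$ trivializes $V_0^{\otimes2}$.

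Expand $V^{\otimes r}$ as a sum of tensor products of these lines. On such a product, $\Phi^{\otimes r}-q^{rn-2i}$ is invertible unless $i=rn/2$ and the corresponding inverse roots have product $1$. By independence, the latter happens exactly when $V_j$ and $V_{-j}$ occur equally often for every $j\neq0$. There are $\nu_r$ such products. As $r\equiv N\pmod2$, each is isomorphic to $\det V$, and $\Phi^{\otimes r}$ acts on it as the identity.

By \eqref{descent} and Proposition \ref{prop:det}, $\Ch^i(\Sht^r)_\pi\otimes_{R_\fp}R'$ is $\cA_\pi^{\oplus\nu_r}$ for $i=rn/2$, and is zero otherwise. Faithful flatness gives the stated dimensions. The same decomposition applies to $\ell$-adic cohomology, compatibly with the cycle class map. That map is an isomorphism for $T(\det V)$, which completes the proof.
\end{proof}

\end{document}
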